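\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bX}{\mathbf X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[The sharp threshold for cubic quasilinear Schr\"odinger flows]{The sharp small data threshold for cubic quasilinear Schr\"odinger flows in two and higher dimensions}
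\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru proved that cubic quasilinear Schr\"odinger flows in $\R^n$, $n\geq3$, have global scattering solutions for small data in $H^s$ with $s>\frac{n+1}2$. In two dimensions they required either more regularity or a conservative nonlinearity. They also conjectured that the exponent $\frac{n+1}2$ cannot be lowered for generic equations.

We determine the threshold for all $n\geq2$ and for metrics of any signature. We prove (i) global well-posedness and scattering for small data in the endpoint space $B^{(n+1)/2}_{2,1}$, and hence in $H^s$ for $s>\frac{n+1}2$, with no structural assumption, and (ii) norm inflation in $H^s$ for generic equations whenever $1<s\leq\frac{n+1}2$. The first result rests on a global Strichartz estimate with a loss of only $1/p$ derivatives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
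\tableofcontents

\section{Introduction}

This article concerns the regularity needed to solve a cubic quasilinear Schr\"odinger equation when the data are small but not localized. Its starting point is the work of Ifrim and Tataru \cite{IT}, extended to indefinite metrics by Ifrim, Pineau and Tataru \cite{IPT}. We have three goals:
\begin{enumerate}[label=\roman*)]
\item to remove the conservative assumption from the two dimensional global result at low regularity;
\item to reach the endpoint regularity, in a Besov space, in every dimension $n\geq2$;
\item to prove the sharpness conjecture of \cite{IT,IPT}, and to settle the Sobolev endpoint which it leaves open.
\end{enumerate}

\subsection{Quasilinear Schr\"odinger flows}
For $u:\R\times\R^n\to\C$ with $u(0)=u_0$ we consider
\begin{equation}\tag{QNLS}\label{qnls}
iu_t+g^{jk}(u)\partial_j\partial_ku=N(u,\partial u),
\end{equation}
where $N$ is a polynomial of degree at most two in $(\partial u,\partial\bar u)$, and
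\begin{equation}\tag{DQNLS}\label{dqnls}
iu_t+g^{jk}(u,\partial u)\partial_j\partial_ku=N(u,\partial u).
\end{equation}
The functions $g$ and $N$ are smooth in the real sense, $g$ is real and symmetric, and $g_0=g(0)$ is nondegenerate. We always assume that the equation is \emph{cubic}: at the origin, $g-g_0$ vanishes to second order and $N$ to third order. After a linear change of coordinates, $g_0=\operatorname{diag}(\varepsilon_1,\dots,\varepsilon_n)$ with $\varepsilon_j=\pm1$. We write
\[
\Delta_0=g_0^{jk}\partial_j\partial_k,\qquad s_0=\frac{n+1}2 .
\]

Local solutions for smooth localized data were constructed by Kenig, Ponce and Vega \cite{KPV} and, for indefinite metrics, by Kenig, Ponce, Rolvung and Vega \cite{KPRV}. Marzuola, Metcalfe and Tataru \cite{MMT2,MMT3} and Pineau and Taylor \cite{PT} treated \eqref{qnls} in $H^s$ for $s>s_0+1$. Building on the one dimensional paper \cite{IT1}, the articles \cite{IT,IPT} lowered this to $s>s_0$ for small data, and gave the following global result.

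\begin{theorem}[\cite{IT,IPT}]\label{t:old}
Small $H^s$ data for \eqref{qnls} yield global scattering solutions in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $n\geq3$ and $s>s_0$;
\item $n=2$ and $s\geq2$;
\item $n=2$, $s>\frac32$, and the equation is conservative.
\end{enumerate}
The same holds for \eqref{dqnls} with all exponents increased by one.
\end{theorem}

Here \emph{conservative} means that the symbol of the phase rotation invariant cubic part is real on the diagonal. The account of \cite{IT} in \cite{IPT2} gives the range $s\geq\frac74$ in (b); our result improves on this as well. Both \cite{IT} and \cite{IPT} also propose the following.

\begin{conjecture}\label{c:sharp}
For generic equations, the range $s>s_0$ for \eqref{qnls}, and $s>s_0+1$ for \eqref{dqnls}, is optimal for local well-posedness, up to the endpoint.
\end{conjecture}

\subsection{Global solutions}
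We call a solution \emph{regular} if it is continuous in time with values in $H^\sigma$ (in $H^{\sigma+1}$ for \eqref{dqnls}), where $\sigma$ is a fixed large integer depending on $n$.

\begin{theorem}\label{t:global}
a) Let $n\geq2$ and $s>s_0$, and let $\cH$ be either $B^{s_0}_{2,1}$ or $H^s$. There is $\epsilon_0>0$ such that for every $u_0\in\cH$ with
\begin{equation}\label{small}
\|u_0\|_{B^{s_0}_{2,1}}\leq\epsilon_0
\end{equation}
the equation \eqref{qnls} has a global solution $u\in C(\R;\cH)$ with these properties:
\begin{enumerate}[label=(\roman*)]
\item $\|u\|_{L^\infty\cH}\lesssim\|u_0\|_{\cH}$.
\item If $u_0\in H^\sigma$, then $u$ is the unique regular solution. In general, $u$ is the unique limit of regular solutions.
\item The map $u_0\mapsto u$ is continuous from $\cH$ to $L^\infty(\R;\cH)$, and Lipschitz from $L^2$ to $L^\infty(\R;L^2)$.
\item The limits $\lim_{t\to\pm\infty}e^{-it\Delta_0}u(t)$ exist in $\cH$ and depend continuously on $u_0$.
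\end{enumerate}
b) The same holds for \eqref{dqnls}, with all regularity indices increased by one.
\end{theorem}

In particular, small data in $H^s(\R^2)$ give global scattering solutions for all $s>\frac32$, whether or not the equation is conservative. The endpoint statement appears to be new in every dimension, even locally in time.

To see where the gain comes from, let $n=2$. The balanced cubic terms are perturbative if $\lambda^2\|u_\lambda\|_{L^4_{t,x}}^4\lesssim\lambda^{-2s}$. The global $L^p_tL^q_x$ bounds in \cite{IT,IPT} lose $2/p$ derivatives, which leads to $s\geq2$. We lose $1/p$ derivatives, which leads exactly to $s\geq\frac32$.

\subsection{Sharpness}
Some equations, such as the cubic NLS, are well-posed below $s_0$, so a converse requires a nondegeneracy condition. Ours is given in Definition~\ref{d:generic}, and equations satisfying it are called \emph{generic}. It involves only the finitely many Taylor coefficients of the cubic part of the equation, and it fails only on a proper algebraic subset of these coefficients.

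\begin{theorem}\label{t:ill}
a) Let $n\geq2$ and let \eqref{qnls} be generic. Assume that either $1<s<s_0$ and $1\leq r\leq\infty$, or $s=s_0$ and $1<r\leq\infty$. Then for every $\epsilon>0$ there are $u_0\in C_c^\infty(\R^n)$ and $T\in(0,\epsilon)$ such that the regular solution exists on $[0,T]$ and
\[
\|u_0\|_{B^s_{2,r}}<\epsilon,\qquad \|u(T)\|_{B^s_{2,\infty}}>\epsilon^{-1}.
\]
b) The same holds for generic \eqref{dqnls}, with $s$ replaced by $s+1$ in both norms.
\end{theorem}

Taking $r=2$ proves Conjecture~\ref{c:sharp} and shows that the Sobolev endpoint is ill-posed. Thus, for generic \eqref{qnls} and $s>1$, small data well-posedness in $H^s$ holds if and only if $s>s_0$, and it is then global. Since $n/2\geq1$, this covers all exponents above scaling. One generic equation is
\begin{equation}\label{example}
iu_t+(1+|u|^2)\Delta_0u=iu(\partial_1u\,\partial_2\bar u-\partial_2u\,\partial_1\bar u).
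\end{equation}
It is phase rotation invariant and conservative, so these assumptions do not lower the threshold. We do not address the large data conjecture of \cite{IT,IPT}.

\subsection{Outline of the paper}
Section~\ref{s:not} contains preliminaries, and Section~\ref{s:fe} states the a priori bounds. The proofs then have four parts.

\medskip
\textbf{I. Densities and bilinear bounds.} In Section~\ref{s:df} we measure a wave by one dimensional densities which move at approximately its group velocity. Bilinear bounds then follow from an interaction functional. Such functionals go back to Glimm \cite{Glimm}; for Schr\"odinger flows see Planchon--Vega \cite{PV}, the div-curl argument of Shao--Zhou \cite{SZ}, and \cite{IT1,IT,IPT}.

\medskip
\textbf{II. Strichartz bounds.} Section~\ref{s:str} contains the main new step. A primitive of the low frequency density serves as a clock for waves of frequency $\lambda$. Its level sets cut space-time into $O(\lambda)$ regions, and in each of them the Strichartz bounds hold without loss. Summing estimates over time intervals is a familiar device, see for instance \cite{BGT}; here the regions are chosen by the solution. Testing against flat waves, and measuring source terms through $L^1$ products, are ideas taken from \cite{IT1,IT}.

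\medskip
\textbf{III. The nonlinear flow.} Section~\ref{s:para} reduces all source terms to a single quadrilinear bound. Theorem~\ref{t:global} follows in Section~\ref{s:gwp}. Neither normal forms nor balanced Morawetz estimates are needed.

\medskip
\textbf{IV. Norm inflation.} In Section~\ref{s:ill} we send a high frequency wave along a thin tube in which the integral in Mizohata's condition \cite{Miz} is large. For other nonlinear uses of this mechanism see Jeong--Oh \cite{JO}. The wave is constructed by weakly nonlinear geometric optics \cite{Rauch}. It is controlled using an escape function as in Doi \cite{Doi} and a diagonalization as in \cite{Chi,KPV}.

\section{Notations and preliminaries}\label{s:not}

Set $\bfu=u$ and $\iota=0$ for \eqref{qnls}, and $\bfu=(u,\partial u)$ and $\iota=1$ for \eqref{dqnls}. Differentiating \eqref{dqnls} shows that in both cases $\bfu$ solves a cubic system of the form \eqref{qnls} with scalar principal part. All our estimates apply to such systems, with $\bar vw$ read as the Hermitian product. By conjugation it suffices to consider $t\geq0$. All solutions below have $\bfu$ small in $L^\infty$, so we may assume that $g$ is uniformly nondegenerate.

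\subsection{Frequency decomposition}
Let $\lambda,\mu,\nu\in\{1,2,4,\dots\}$. We write $u=\sum u_\lambda$, $u_\lambda=P_\lambda u$, for the Littlewood--Paley decomposition, and $u_{\leq\lambda}$, $u_{<\lambda}$ for its partial sums. Fix a small $\kappa$ and a large dyadic $K$, both depending only on $n$. We split further
\[
P_\lambda=\sum_{Q\in\cQ_\lambda}P_Q,\qquad u_Q=P_Qu,
\]
where $\cQ_\lambda$ consists of $O(1)$ balls $Q=B(\xi_Q,\kappa\lambda)$. Here $|\xi_Q|\leq2\lambda$, and $|\xi_Q|\geq\lambda/2$ if $\lambda>1$. The symbol of $P_Q$ is supported in $Q$ and is smooth on the scale $\lambda$.

Two balls $Q\in\cQ_\lambda$, $Q'\in\cQ_\mu$ with $\mu\leq\lambda$ are \emph{transversal} if $|\xi_Q-\xi_{Q'}|\geq\lambda/20$. This is automatic when $\mu\leq\lambda/8$.

A pair $(p,q)$ is \emph{admissible} if $\frac2p+\frac nq=\frac n2$, $p\geq2$ and $q<\infty$. For any signature and any two admissible pairs, Keel and Tao \cite{KT} give
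\begin{equation}\label{KT}
\|w\|_{L^pL^q}\lesssim\|w(0)\|_{L^2}+\|L_0w\|_{L^{p_1'}L^{q_1'}},\qquad L_0=i\partial_t+\Delta_0 .
\end{equation}

\subsection{Regular solutions and nontrapping}
A metric is \emph{nontrapping} if all its nontrivial bicharacteristics escape to spatial infinity in both time directions. We use the following existence result. It is proved in \cite{MMT3} for definite metrics. For indefinite metrics see \cite[Theorem 1.3 and Remarks 1.5, 1.6]{PT}; it is also recorded in \cite{IPT}.

\begin{theorem}[\cite{MMT3,PT}]\label{t:regular}
Let $k$ be sufficiently large, depending on $n$. If $u_0\in H^k$ and $g(\bfu_0)$ is uniformly nondegenerate and nontrapping, then for some $T>0$ the cubic problem \eqref{qnls} or \eqref{dqnls} has a unique solution in $C([-T,T];H^k)$.
\end{theorem}

This gives a continuation principle. Suppose that a regular solution on $[0,T)$ has $\bfu$ bounded in $H^\sigma$. By the equation, $\bfu(t)$ converges in $H^{\sigma-1}$ as $t\to T$, and the limit belongs to $H^\sigma$. If the limit has a nontrapping metric, we solve from time $T$ in both directions and use uniqueness in $H^{\sigma-1}$. Hence the solution extends past $T$ as a regular solution.

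Let $H_g$ be the Hamilton field of $g(\xi,\xi)=g^{jk}\xi_j\xi_k$. Put $c=1/(10\sqrt n)$ and
\[
\cC=\{\xi:\ |\xi_j|\leq c|\xi|\text{ for all }j\geq2\}.
\]

\begin{lemma}\label{l:escape}
For $C_0,M\geq1$ there are $\delta>0$ and smooth functions $\psi_j(\xi)$, homogeneous of degree zero, with the following property. Let $w_1,\dots,w_n$ be positive continuous functions on $\R$ with $\int w_1\leq M$ and $\int w_j\leq\delta$ for $j\geq2$. Set
\[
w(x)=\min_jw_j(x_j),\qquad\Theta(x,\xi)=\sum_j\psi_j(\xi)\int_{-\infty}^{x_j}w_j .
\]
If $g$ is a $C^2$ metric with $|g-g_0|\leq\delta$ and $|\partial g|\leq w$, then $g$ is nontrapping and
\begin{equation}\label{escape}
H_g\Theta\geq C_0w|\xi|\ \text{ in }\cC,\qquad H_g\Theta\geq C_0e^{2\|\Theta\|_\infty}w|\xi|\ \text{ outside }\cC .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be smooth, odd and nondecreasing, equal to $0$ on $[0,c/2]$ and to $1$ on $[c,\infty)$. Take $\psi_j=C_j\varepsilon_j\psi(\xi_j/|\xi|)$, with $C_j=\delta^{-1}$ for $j\geq2$. Then $\|\Theta\|_\infty\leq C_1M+n$.

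If $\delta\leq c/4$, the $x$ derivatives in $H_g\Theta$ contribute at least $\frac c2|\xi|\sum|\psi_j|w_j$. The $\xi$ derivatives contribute $O(w|\xi|)$ in $\cC$, where $\psi_1=\pm C_1$ is locally constant, and $O(C_1Mw|\xi|)$ elsewhere. Outside $\cC$ we have $|\psi_j|=\delta^{-1}$ for some $j\geq2$. Choosing first $C_1$ large and then $\delta$ small gives \eqref{escape}.

Since $\Theta$ is bounded, $\int w|\xi|\,dt$ is finite along each bicharacteristic. As $|\frac d{dt}\log|\xi||\lesssim w|\xi|$, the size of $\xi$ stays bounded above and below. So the curve is global, has bounded speed, and spends finite time in every compact set. It therefore escapes.
\end{proof}

When an index $j$ is fixed, $x'$ denotes the variables other than $x_j$. Bernstein's inequality in $x'$ gives
\[
\int\sup_{x'}(|u|^2+|\partial u|^2)\,dx_j\lesssim\|u\|^2_{B^{s_0}_{2,1}}.
\]
Hence $g(\bfu)$ is nontrapping whenever $\bfu\in H^\sigma$ is small in $B^{s_0}_{2,1}$.

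\section{A frequency envelope formulation of the results}\label{s:fe}

Fix $R>\max(s,\sigma)$. Following Tao \cite{Tao}, we associate to $u_0$ the envelope
\[
c_\lambda=\sup_\nu\ \min(1,\nu/\lambda)^R\,\|P_\nu u_0\|_{L^2}.
\]
It is nonincreasing, and $c_\lambda\leq2^Rc_{2\lambda}$. By Young's inequality,
\begin{equation}\label{env}
\|\lambda^{s'}c_\lambda\|_{\ell^r}\approx\|u_0\|_{B^{s'}_{2,r}},\qquad0<s'<R .
\end{equation}

\begin{theorem}\label{t:fe}
There is $\epsilon_0>0$ such that every regular solution of a system \eqref{qnls} on $[0,T]$ with data obeying \eqref{small} satisfies, uniformly in $T$,
\begin{align}
\|u_\lambda\|_{L^pL^q}&\lesssim\lambda^{\frac1p}c_\lambda,\qquad(p,q)\text{ admissible},\label{fe-str}\\
\|u_\lambda\|_{L^4_{t,x}}&\lesssim\lambda^{\frac{n-1}4}c_\lambda,\label{fe-4}\\
\|u_\lambda u_\mu\|_{L^2_{t,x}}&\lesssim\mu^{\frac{n-1}2}\lambda^{-\frac12}c_\lambda c_\mu,\qquad\mu\leq\lambda/8.\label{fe-bi}
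\end{align}
Any two such solutions satisfy
\begin{equation}\label{fe-diff}
\|u^1-u^2\|_{L^\infty L^2}\lesssim\|u^1(0)-u^2(0)\|_{L^2}.
\end{equation}
\end{theorem}

For $n\geq3$ a stronger $L^4$ bound is obtained in \cite{IT}, but \eqref{fe-4} suffices here. In Sections~\ref{s:df}--\ref{s:para} we work on a compact interval $I=[0,T]$, and no constant depends on $T$.

\section{Density-flux relations and bilinear bounds}\label{s:df}

\subsection{One dimensional densities}
A \emph{density} is a function $m(t,y)\geq0$ on $I\times\R$, together with a real flux $J$, such that $m,J\in C(I;W^{1,1})$ and $m\in C^1(I;L^1)$. We set
\[
F=m_t+J_y,\qquad[m]=\|m\|_{L^\infty L^1}+\|F\|_{L^1_{t,y}}.
\]
We say that its \emph{speed} lies in $[a,b]$ if $am\leq J\leq bm$. Densities with speed in a given interval form a convex cone. This cone is preserved by convolution in $y$ with nonnegative integrable kernels.

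\begin{lemma}\label{l:int}
Let $m$ and $m'$ be densities with speeds in $[a,b]$ and $[b+\Lambda,b']$, where $\Lambda>0$. Define
\begin{equation}\label{clock}
e(t)=\|F(t)\|_{L^1},\qquad\varphi(t,y)=\int_{-\infty}^ym(t,z)\,dz+2\int_0^te .
\end{equation}
Then $0\leq\varphi\leq2[m]$ and $|\varphi_t|\leq|J|+3e$. For every interval $\mathcal I$,
\begin{equation}\label{local-int}
\iint_{\{\varphi\in\mathcal I\}}(\Lambda m+e)\,m'\,dy\,dt\leq|\mathcal I|\,[m'].
\end{equation}
In particular $\Lambda\iint mm'\leq2[m][m']$.
\end{lemma}

\begin{proof}
We have $\varphi_y=m$ and $\varphi_t=-J+\int_{-\infty}^yF+2e$. This gives the pointwise bounds, and also
\[
m'\varphi_t+J'\varphi_y\geq(\Lambda m+e)m'.
\]
For a bounded nondecreasing $C^1$ function $\Phi\geq0$,
\[
\frac d{dt}\int\Phi(\varphi)m'\,dy=\int\Phi'(\varphi)(m'\varphi_t+J'\varphi_y)\,dy+\int\Phi(\varphi)F'\,dy .
\]
Hence $\iint\Phi'(\varphi)(\Lambda m+e)m'\leq\|\Phi\|_\infty[m']$. Now let $\Phi'$ approximate $1_{\mathcal I}$ from above.
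\end{proof}

\subsection{Function spaces}
\begin{definition}\label{d:spaces}
Let $Q\in\cQ_\lambda$. The norm $\|v\|_{S_Q}$ is the infimum of all $A$ with the following property. For each $j$ there is a density $m$ with $[m]\leq A^2$, with speed within $\lambda/(40\sqrt n)$ of $2\varepsilon_j\xi_{Q,j}$, and such that
\begin{equation}\label{dom}
\|v(t,x_j,\cdot)\|^2_{L^2_{x'}}+\lambda^{1-n}\|v(t,x_j,\cdot)\|^2_{L^\infty_{x'}}\leq m(t,x_j).
\end{equation}
We also set
\[
\|v\|_{X_Q}=\|v\|_{S_Q}+\lambda^{-\frac{n-1}4}\|v\|_{L^4_{t,x}},\qquad\|f\|_{Y_Q}=\sup_{\|w\|_{X_Q}\leq1}\iint|f||w|\,dx\,dt,
\]
and
\[
\|u\|_\lambda=\max_{Q\in\cQ_\lambda}\|u_Q\|_{X_Q},\qquad\|u\|_{\bX}=\sum_\lambda\lambda^{s_0}\|u\|_\lambda .
\]
\end{definition}

No frequency localization is required in $S_Q$, $X_Q$ or $Y_Q$. Their norms are translation invariant and monotone in the modulus of the function, and $S_Q$ controls $L^\infty L^2$. The triangle inequality in $S_Q$ follows from $|v+w|^2\leq|v|^2/\theta+|w|^2/(1-\theta)$. Convolution in $x$ with an integrable kernel $k$ is bounded on these spaces, since $|k*v|^2\leq\|k\|_{L^1}|k|*|v|^2$. In particular, $\lambda^{-|\alpha|}\partial^\alpha$ is bounded on functions with Fourier support in $Q$.

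\begin{lemma}\label{l:bi}
If $Q\in\cQ_\lambda$ and $Q'\in\cQ_\mu$ are transversal and $\mu\leq\lambda$, then
\begin{equation}\label{bi}
\|vw\|_{L^2_{t,x}}\lesssim\mu^{\frac{n-1}2}\lambda^{-\frac12}\|v\|_{S_Q}\|w\|_{S_{Q'}}.
\end{equation}
\end{lemma}

\begin{proof}
For some $j$, the two speed intervals are at distance at least $\lambda/(20\sqrt n)$. Estimate $v$ in $L^2_{x'}$ and $w$ in $L^\infty_{x'}$, and apply Lemma~\ref{l:int}.
\end{proof}

Let $\rho_\ell(y)=\ell/(\pi(1+\ell^2y^2))$. Then $|\rho_\ell'|\leq\ell\rho_\ell$ and $\rho_\ell*\rho_\ell\leq2\rho_\ell$.

\begin{lemma}\label{l:mass}
Let $L=L_0+\partial_jh^{jk}\partial_k$, where $h\in C(I;W^{1,\infty})$ is real and symmetric and $|h|\leq\kappa$. If $v\in C^1(I;L^2)$ has Fourier support in the doubled ball $2Q$, then
\begin{equation}\label{mass}
\|v\|_{S_Q}^2\lesssim\|v(0)\|_{L^2}^2+\|\bar v\,Lv\|_{L^1_{t,x}}.
\end{equation}
\end{lemma}

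\begin{proof}
With $g=g_0+h$, we have
\[
\partial_t|v|^2+\partial_j\big(2g^{jk}\Im(\bar v\partial_kv)\big)=2\Im(\bar v\,Lv).
\]
Fix $j$ and put $\ell=\kappa\lambda$. Integrate in $x'$ and convolve with $\rho_\ell$. This gives a density $m=\rho_\ell*\|v\|^2_{L^2_{x'}}$ with $[m]$ bounded by the right side of \eqref{mass}.

Both $v$ and $\ell^{-1}(\partial-i\xi_Q)v$ are convolutions of $v$ with kernels of size $\ell^n\la\ell x\ra^{-2n-2}$. By Minkowski's and the Cauchy--Schwarz inequalities,
\[
\|v\|^2_{L^2_{x'}}+\ell^{-2}\|(\partial-i\xi_Q)v\|^2_{L^2_{x'}}+\ell^{1-n}\|v\|^2_{L^\infty_{x'}}\leq C_nm .
\]
Thus a multiple of $m$ satisfies \eqref{dom}. Moreover,
\[
|2g^{jk}\Im(\bar v\partial_kv)-2\varepsilon_j\xi_{Q,j}|v|^2|\leq C_n\big(\ell|v|^2+|v||(\partial-i\xi_Q)v|\big).
\]
It follows that $|J-2\varepsilon_j\xi_{Q,j}m|\leq C_n\kappa\lambda m$. Since $C_n$ is independent of $\kappa$, the speed is in the required interval once $\kappa$ is small.
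\end{proof}

\section{Strichartz bounds for the paradifferential flow}\label{s:str}

From now on $h(u)=g(u)-g_0$. Given $u^1,u^2\in C(I;H^\sigma)$, set $u^\theta=\theta u^1+(1-\theta)u^2$ and
\begin{equation}\label{para}
L_\lambda=L_0+\partial_jh^{jk}_{[\lambda]}\partial_k,\qquad h_{[\lambda]}=\int_0^1h(u^\theta_{\leq\lambda/K^2})\,d\theta .
\end{equation}
We take $u^1=u^2$ for a single solution, and use the general case for differences.

\begin{proposition}\label{p:lin}
Assume that $\|u^1\|_{\bX},\|u^2\|_{\bX}\leq\epsilon\ll1$. If $v\in C^1(I;L^2)$ has Fourier support in $Q\in\cQ_\lambda$, then for all admissible $(p,q)$,
\begin{equation}\label{lin}
\|v\|_{X_Q}+\lambda^{-\frac1p}\|v\|_{L^pL^q}\lesssim\|v(0)\|_{L^2}+\|L_\lambda v\|_{Y_Q}.
\end{equation}
\end{proposition}

\begin{proof}
Write $f=L_\lambda v$ and $D=\|v\|_{S_Q}+\|f\|_{Y_Q}$.

\medskip
\emph{Step 1: the clock.} Suppose that $\lambda\geq K^2$. Choose $j$ with $|2\xi_{Q,j}|\geq\lambda/\sqrt n$. After a reflection we may assume that $\varepsilon_j\xi_{Q,j}>0$.

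For $i=1,2$ and $Q'\in\cQ_\mu$, let $m^i_{Q'}$ be a density as in Definition~\ref{d:spaces} for $u^i_{Q'}$ in the direction $j$, with $[m^i_{Q'}]\leq2\|u^i\|_\mu^2$. By frequency localization,
\[
|u^i_{Q'}|^2+\mu^{-2}|\partial u^i_{Q'}|^2\lesssim\mu^{n-1}\rho_\mu*m^i_{Q'}.
\]
Define
\[
m=\sum_{i=1,2}\ \sum_{\mu\leq\lambda/K^2}\ \sum_{Q'\in\cQ_\mu}\mu^n\rho_\mu*m^i_{Q'}.
\]
The speed of this density is at most $5\lambda/K^2$ in absolute value. Since $2s_0=n+1$ and $\sum\mu^{-1}\leq2$, the Cauchy--Schwarz inequality and the properties of $\rho_\mu$ give
\begin{equation}\label{m}
[m]+\|m\|_{L^\infty}\lesssim\epsilon^2,\qquad|m_y|\leq\lambda m,\qquad|h_{[\lambda]}|+\lambda^{-1}|\partial h_{[\lambda]}|\lesssim m(t,x_j).
\end{equation}
Let $e$ and $\varphi$ be as in \eqref{clock}. Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi^2(\cdot-k)=1$, and set
\[
\chi_k=\chi(\lambda\varphi(t,x_j)-k),\qquad\Omega_k=\{|\lambda\varphi-k|\leq1\}.
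\]
Only $O(\lambda)$ of the $\chi_k$ are nonzero. The speeds associated to $Q$ exceed that of $m$ by $\gtrsim\lambda$. Therefore \eqref{local-int} yields, for every function $w$ and every $k$,
\begin{equation}\label{smoothing}
\lambda\iint_{\Omega_k}(\lambda m+e)|w|^2\,dx\,dt\lesssim\|w\|_{S_Q}^2 .
\end{equation}
If $\lambda<K^2$, then $h_{[\lambda]}=0$ and we take $m=e=\varphi=0$.

\medskip
\emph{Step 2: the estimate in one region.} By \eqref{m} and Lemma~\ref{l:int},
\[
|\partial_t\chi_k|+\lambda|\partial\chi_k|+|\partial^2\chi_k|\lesssim\lambda(\lambda m+e)1_{\Omega_k}.
\]
Hence $L_0(\chi_kv)=\chi_kf+R_k$, where
\[
|R_k|\lesssim\lambda(\lambda m+e)1_{\Omega_k}\sum_{|\alpha|\leq2}\lambda^{-|\alpha|}|\partial^\alpha v| .
\]
By \eqref{smoothing} and the Cauchy--Schwarz inequality, $\|R_k\|_{Y_Q}\lesssim\|v\|_{S_Q}$.

Let $\tilde P$ have a real smooth symbol, equal to $1$ on $Q$ and supported in $2Q$. Given $\phi\in C_c^\infty$, solve $L_0w=\tilde P\phi$ with $w(T)=0$. By \eqref{KT}, all admissible norms of $w$ are bounded by $\|\phi\|_{L^{p'}L^{q'}}$. Lemma~\ref{l:mass} then gives the same bound for $\|w\|_{S_Q}$. We also have Bernstein's inequality
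\begin{equation}\label{bern}
\|w\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}4}\|w\|_{L^4L^{\frac{2n}{n-1}}},
\end{equation}
where the pair on the right is admissible. Thus $\|w\|_{X_Q}\lesssim\|\phi\|_{L^{p'}L^{q'}}$. Pairing the equation for $\chi_kv$ with $w$, we obtain
\begin{equation}\label{piece}
\|\tilde P(\chi_kv)\|_{L^pL^q}\lesssim\|v(0)\|_{L^2}+\|\chi_kf+R_k\|_{Y_Q}\lesssim D .
\end{equation}
By \eqref{bern}, also $\|\tilde P(\chi_kv)\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}4}D$.

\medskip
\emph{Step 3: summation.} We have
\[
v=\sum_k\chi_k\tilde P(\chi_kv)+\sum_k\chi_k[\chi_k,\tilde P]v .
\]
The $\chi_k$ have bounded overlap and Lipschitz constant $O(\epsilon^2\lambda)$ in $x$. So the second sum is an operator of norm $O(\epsilon^2)$ on every $L^pL^q$, and it can be absorbed. For $p\leq q$, bounded overlap and Minkowski's inequality then give
\[
\|v\|_{L^pL^q}\lesssim\Big(\sum_k\|\tilde P(\chi_kv)\|^p_{L^pL^q}\Big)^{1/p}.
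\]
There are $O(\lambda)$ terms. We conclude that $\|v\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-1}4}D$, and that $\|v\|_{L^pL^q}\lesssim\lambda^{\frac1p}D$ for admissible pairs with $p\leq q$. The other admissible pairs follow by interpolation with $L^\infty L^2$.

Finally, Lemma~\ref{l:mass} shows that $\|v\|_{X_Q}$ is finite and that
\[
\|v\|_{S_Q}^2\lesssim\|v(0)\|_{L^2}^2+\|v\|_{X_Q}\|f\|_{Y_Q}.
\]
Together with $\|v\|_{X_Q}\lesssim D$, this proves \eqref{lin}.
\end{proof}

\section{A paradifferential expansion of the equation}\label{s:para}

\subsection{A quadrilinear bound}
Below, $v^\pm$ stands for a component of $v$ or of $\bar v$.

\begin{lemma}\label{l:quad}
Let $Q,Q^1,Q^2,Q^3$ be four balls whose dyadic frequencies, in decreasing order, are $\lambda_1\geq\lambda_2\geq\lambda_3\geq\lambda_4$. Let $v^i$ have Fourier support in $Q^i$, with $\|v^i\|_{X_{Q^i}}\leq1$. Suppose that for some $\mu\leq\lambda_2$,
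\begin{equation}\label{A}
\|A\|_{L^\infty}\lesssim1,\qquad\|\partial_x^\alpha A\|_{L^\infty}\lesssim_\alpha\mu^{|\alpha|-\frac12}\quad(|\alpha|\geq1).
\end{equation}
Then
\[
\|P_Q(A\,v^{1,\pm}v^{2,\pm}v^{3,\pm})\|_{Y_Q}\lesssim\gamma\cK,\qquad\cK=(\lambda_3\lambda_4)^{\frac{n-1}2}(\lambda_1\lambda_2)^{-\frac12}.
\]
Here $\gamma=\lambda_1$ if $\lambda_4>\lambda_1/K$, $\gamma=(\mu/\lambda_1)^{R+n+3}$ if $\lambda_2\leq\lambda_1/K$, and $\gamma=1$ otherwise.
\end{lemma}

\begin{proof}
Test against $w$ with $\|w\|_{X_Q}\leq1$, and move the modulus of the kernel of $P_Q$ onto $|w|$. Label the four resulting functions $v_1,\dots,v_4$, their balls $Q_i$ and the centers $\xi_i$ in the order of the $\lambda_i$. Let $\mathcal I=\iint|v_1v_2v_3v_4|$.

If $\lambda_4>\lambda_1/K$, four $L^4$ bounds give $\mathcal I\lesssim\lambda_1^{n-1}\approx\lambda_1\cK$.

Assume now that $\lambda_4\leq\lambda_1/K$, so that $Q_1,Q_4$ are transversal. If $Q_2,Q_3$ are also transversal, two applications of \eqref{bi} give $\mathcal I\lesssim\cK$. If not, then $\lambda_2\approx\lambda_3$ and
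\[
\mathcal I\leq\|v_1v_4\|_{L^2}\|v_2\|_{L^4}\|v_3\|_{L^4}\lesssim\lambda_1^{\frac12}\cK .
\]
Split $A=A^{lo}+A^{hi}$ with a smooth cutoff, so that $A^{lo}$ has Fourier support in $|\xi|\leq\lambda_1/100$. By \eqref{A},
\[
\|A^{hi}\|_{L^\infty}\lesssim\lambda_1^{-\frac12}(\mu/\lambda_1)^{R+n+3}.
\]
So the contribution of $A^{hi}$ is acceptable.

The contribution of $A^{lo}$ vanishes, by Fourier support, unless
\begin{equation}\label{sum}
|\pm\xi_1\pm\xi_2\pm\xi_3|\leq\lambda_1/40
\end{equation}
for some choice of signs. This forces $\lambda_2\geq\lambda_1/8$, so $\gamma=1$ and $Q_2,Q_4$ are transversal. If neither $Q_2,Q_3$ nor $Q_1,Q_3$ were transversal, the left side of \eqref{sum} would be at least $|\xi_1|-3\lambda_1/20\geq\lambda_1/4$, which is impossible. Hence the four balls form two transversal pairs, with $Q_1$ and $Q_2$ in different pairs. By \eqref{bi}, $\mathcal I\lesssim\cK$.
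\end{proof}

\subsection{The source terms}
Write the equation as
\[
L_0u=\cF(u),\qquad\cF(u)=N(u,\partial u)-h^{jk}(u)\partial_j\partial_ku .
\]
One bound for the differential $D\cF$ will serve for both solutions and differences.

\begin{proposition}\label{p:source}
Let $u,v\in C(I;H^\sigma)$ with $\|u\|_{\bX}\leq\epsilon\leq1$, and let $Q\in\cQ_\lambda$. Let $U$ be either $u$ or $u_{<\nu}+\theta u_\nu$, where $0\leq\theta\leq1$. Then
\begin{equation}\label{source}
\big\|P_QD\cF(U)v_\nu+\partial_j\big(h^{jk}(u_{\leq\lambda/K^2})\partial_kP_Qv_\nu\big)\big\|_{Y_Q}\lesssim\epsilon^2\min\Big(\frac\lambda\nu,\frac\nu\lambda\Big)^{\frac12}\|v\|_\nu .
\end{equation}
For the second choice of $U$ and $\nu\leq\lambda$, the exponent $\frac12$ can be replaced by $R+1$.
\end{proposition}

\begin{proof}
Normalize $\|v\|_\nu=1$ and put $\epsilon_\mu=\mu^{s_0}\|u\|_\mu$, so that $\sum\epsilon_\mu\leq\epsilon$. In both cases $U=\sum U_\mu$, where $U_\mu=\theta_\mu u_\mu$ and $0\leq\theta_\mu\leq1$. We have
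\[
D\cF(U)v=-h^{jk}(U)\partial_j\partial_kv+a_1\,\partial v^\pm+a_2\,v^\pm .
\]
Put $a_0=-h$. Each $a_l$ is a polynomial in the derivatives of $U$ and $\bar U$, with coefficients smooth in $U$, and with at most $l$ derivatives in each monomial. It vanishes to second order at zero.

\medskip
\emph{Step 1: expansion.} For any such function $a$ vanishing at zero,
\[
a(U)=\sum_{\mu}\int_0^1Da(U_{<\mu}+\tau U_\mu)U_\mu\,d\tau .
\]
Apply this to $a_l$, and then again to the coefficients of $Da_l$. Then $a_l$ becomes a sum over $\mu_1\geq\mu_2$ of boundedly many terms
\[
\mu_1^l\,A\,\big(\mu_1^{-|\alpha_1|}\partial^{\alpha_1}u^\pm_{\mu_1}\big)\big(\mu_2^{-|\alpha_2|}\partial^{\alpha_2}u^\pm_{\mu_2}\big).
\]
Up to a bounded factor, $A$ is $\mu_2^{|\alpha_1|+|\alpha_2|-l}$ times an average of second derivatives of $a_l$. These are evaluated at functions $U'=U_{<\mu_2}+\tau U_{\mu_2}$. Bernstein's inequality gives $\|U'\|_{L^\infty}\lesssim\epsilon$ and $\|\partial^\alpha U'\|_{L^\infty}\lesssim\epsilon\mu_2^{|\alpha|-1/2}$ for $|\alpha|\geq1$. Hence $A$ satisfies \eqref{A} with $\mu=\mu_2$.

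Let $\lambda_1\geq\dots\geq\lambda_4$ be the rearrangement of $\lambda,\nu,\mu_1,\mu_2$. By Lemma~\ref{l:quad}, the corresponding term of $P_QD\cF(U)v_\nu$ is bounded in $Y_Q$ by
\begin{equation}\label{term}
\epsilon_{\mu_1}\epsilon_{\mu_2}\,\frac\gamma{\mu_2}\,\mu_1^{l-1}\nu^{2-l}\,(\lambda\nu)^{\frac{n-1}2}(\lambda_1\lambda_2)^{-\frac n2}.
\end{equation}
Call a term \emph{paradifferential} if $l=0$, $\lambda/K<\nu<K\lambda$ and $\mu_1\leq\lambda/K^2$.

\medskip
\emph{Step 2: the other terms.} Suppose first that $\lambda_2>\lambda_1/K$. If $l=0$ and the term is not paradifferential, then $\mu_1>\lambda_1/K^3$. So for every $l$ we have $\mu_1^{l-1}\nu^{2-l}\lesssim\lambda_1$. Also $\gamma\lesssim\mu_2$. Thus \eqref{term} is bounded by
\begin{equation}\label{term2}
\epsilon_{\mu_1}\epsilon_{\mu_2}(\lambda\nu/\lambda_1^2)^{\frac{n-1}2}\leq\epsilon_{\mu_1}\epsilon_{\mu_2}\min(\lambda/\nu,\nu/\lambda)^{\frac12}.
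\end{equation}
If $\lambda_2\leq\lambda_1/K$, use instead $\mu_1^{l-1}\nu^{2-l}\leq\lambda_1^2/\mu_2$ and $\lambda_2\geq\mu_2$. This gives \eqref{term2} with an extra factor $(\mu_2/\lambda_1)^{R+1}$.

In both cases we can sum over $\mu_1$ and $\mu_2$. If $U=u_{<\nu}+\theta u_\nu$ and $\lambda\geq K\nu$, then only the second case occurs, and $\mu_2\leq\nu$. This gives the improved exponent.

\medskip
\emph{Step 3: the paradifferential terms.} If $\nu\notin(\lambda/K,K\lambda)$, there are no such terms and $P_Qv_\nu=0$. Otherwise put $\tilde u=u_{\leq\lambda/K^2}$ and $\tilde h=h(\tilde u)$. These terms add up to $-P_Q(\tilde h^{jk}\partial_j\partial_kv_\nu)$, so it remains to estimate
\[
-[P_Q,\tilde h^{jk}]\partial_j\partial_kv_\nu+(\partial_j\tilde h^{jk})\partial_kP_Qv_\nu .
\]
By the fundamental theorem of calculus, this is a superposition, of total mass $O(\lambda)$, of products of a translate of $\partial\tilde h$ and a translate of some $v_{Q'}$, $Q'\in\cQ_\nu$.

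Now $|\partial\tilde h|\lesssim|\tilde u||\partial\tilde u|$. If $w$ is bounded in $X_Q$ or in $X_{Q'}$, then \eqref{bi} gives, uniformly under translations,
\[
\|\tilde uw\|_{L^2}+\|\partial\tilde u\,w\|_{L^2}\lesssim\lambda^{-\frac12}\sum_\mu\mu^{\frac{n+1}2}\|u\|_\mu\leq\epsilon\lambda^{-\frac12}.
\]
Pair one low frequency factor with $v_{Q'}$ and the other with the test function. This yields the bound $O(\epsilon^2)$ in $Y_Q$.
\end{proof}

\section{The global well-posedness result}\label{s:gwp}

\subsection{A priori bounds: proof of Theorem~\ref{t:fe}}
Define $L_\lambda$ by \eqref{para} with $u^1=u^2=u$. On the interval $[0,T']\subset[0,T]$ set
\[
d_\lambda^2=\max_{Q\in\cQ_\lambda}\Big(\|u_Q\|^2_{L^\infty L^2}+\|\bar u_QL_\lambda u_Q\|_{L^1_{t,x}}+\lambda^{-\frac{n-1}2}\|u_Q\|^2_{L^4_{t,x}}\Big).
\]
Since $u$ is regular, $d_\lambda=O_u(\lambda^{n+2-\sigma})$. So $d(T')=\sum\lambda^{s_0}d_\lambda$ is finite and continuous in $T'$, and $d(0)\lesssim\epsilon_0$.

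Assume that $d(T')\leq\epsilon$, where $\epsilon$ is small. Then $|h_{[\lambda]}|\leq\kappa$, and Lemma~\ref{l:mass} gives $\|u\|_\lambda\lesssim d_\lambda$. From the identity
\[
\cF(u)=\sum_\nu\int_0^1D\cF(u_{<\nu}+\theta u_\nu)u_\nu\,d\theta
\]
and Proposition~\ref{p:source} we obtain
\begin{equation}\label{Lu}
\|L_\lambda u_Q\|_{Y_Q}\lesssim\epsilon^2\Big(\sum_{\nu\leq\lambda}(\nu/\lambda)^{R+1}d_\nu+\sum_{\nu>\lambda}(\lambda/\nu)^{\frac12}d_\nu\Big).
\end{equation}
On the other hand, Proposition~\ref{p:lin} gives
\begin{equation}\label{dl}
d_\lambda\lesssim c_\lambda+\max_Q\|L_\lambda u_Q\|_{Y_Q}.
\end{equation}
Multiply by $\lambda^{s_0}$ and sum. This yields $d(T')\lesssim\epsilon_0+\epsilon^2d(T')$, and hence $d(T')\lesssim\epsilon_0$. For $\epsilon_0\ll\epsilon$, continuity shows that this holds up to $T'=T$.

For $\delta>0$, the number $B=\sup d_\lambda/(c_\lambda+\delta)$ is finite. By \eqref{Lu}, \eqref{dl} and the properties of $c_\lambda$, we have $B\lesssim1+\epsilon^2B$. Letting $\delta\to0$ gives
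\[
\|u\|_\lambda+\max_Q\|L_\lambda u_Q\|_{Y_Q}\lesssim c_\lambda .
\]
The bounds \eqref{fe-str}--\eqref{fe-bi} now follow from \eqref{lin} and \eqref{bi}.

The difference $v=u^1-u^2$ of two solutions solves $L_0v=\int_0^1D\cF(u^\theta)v\,d\theta$. Apply Proposition~\ref{p:source} with $U=u^\theta$, and then Proposition~\ref{p:lin}, to get
\[
\|v\|_\lambda\lesssim\|P_\lambda v(0)\|_{L^2}+\|P_{\lambda/2}v(0)\|_{L^2}+\|P_{2\lambda}v(0)\|_{L^2}+\epsilon^2\sum_\nu\min(\lambda/\nu,\nu/\lambda)^{\frac12}\|v\|_\nu ,
\]
with $P_{1/2}=0$. Taking $\ell^2$ norms and absorbing the sum proves \eqref{fe-diff}. \qed

\subsection{Regular and rough solutions: proof of Theorem~\ref{t:global}}
We write the argument for \eqref{qnls}. For \eqref{dqnls} one applies Theorem~\ref{t:fe} to $\bfu$.

Let $u_0\in H^\sigma$ satisfy \eqref{small}. By \eqref{env} and \eqref{fe-str} with $p=\infty$, the local solution remains bounded in $H^\sigma$ and small in $B^{s_0}_{2,1}$. The same is true of its limit at any finite time, which is therefore nontrapping. By the continuation principle of Section~\ref{s:not}, the solution is global.

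For general $u_0$, decrease $\epsilon_0$ by a constant factor and consider the solutions with data $P_{\leq\nu}u_0$. Their envelopes are $O(c_\lambda)$. By \eqref{fe-diff} they form a Cauchy sequence in $L^\infty L^2$. By \eqref{fe-str} their high frequency tails are uniformly small in $\cH$. So they converge in $L^\infty\cH$ to a solution $u\in C(\R;\cH)$, which inherits \eqref{fe-str}--\eqref{fe-diff}. This proves (i), (ii) and the Lipschitz bound in (iii).

The envelope is sublinear in the data. So by \eqref{env}, a sequence of data converging in $\cH$ has envelopes with uniformly small tails. Together with \eqref{fe-diff}, this gives the continuity in (iii).

\subsection{Scattering}
Since $s_0-\frac{n-1}4>1$, the bound \eqref{fe-4} shows that $u,\partial u\in L^4(\R^{1+n})$. We can write $\cF(u)=\partial_jf^j+f^0$ with
\[
|f^j|+|f^0|\lesssim(|u|+|\partial u|)^3\in L^{4/3}(\R^{1+n}).
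\]
By Bernstein's inequality, $P_\lambda\cF(u)$ lies in the dual of $L^4L^{2n/(n-1)}$. So \eqref{KT} shows that each $e^{-it\Delta_0}u_\lambda(t)$ converges in $L^2$ as $t\to\pm\infty$. The envelope bound upgrades this to convergence of $e^{-it\Delta_0}u(t)$ in $\cH$. The limits depend continuously on $u_0$ by (iii). This completes the proof of Theorem~\ref{t:global}. \qed

\section{Norm inflation at and below the threshold}\label{s:ill}

In this section $x'=(x_2,\dots,x_n)$. We write $p$ for the argument $\partial u$ of $g$ and $N$, and $\partial_{p_l}$ for the complex (Wirtinger) derivative.

\subsection{The generic condition}
Given $z\in\C$ and $\xi,\eta\in\R^n$, define real linear functions of $\omega\in\C$ as follows. For \eqref{qnls},
\[
\dot g(\omega)=\frac d{d\tau}\Big|_{\tau=0}g(z+\tau\omega),\qquad\dot\beta(\omega)=\frac d{d\tau}\Big|_{\tau=0}\xi_l\,\partial_{p_l}N(z,\tau\omega\eta).
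\]
For \eqref{dqnls},
\[
\dot g(\omega)=\frac d{d\tau}\Big|_{\tau=0}g(z,\tau\omega\eta),\qquad\dot\beta(\omega)=-\omega\,\xi_l\,\partial_{p_l}g^{jk}(z,0)\eta_j\eta_k .
\]
Define $\zeta\in\C$ by $\dot g(\omega)(\xi,\xi)=\Re(\bar\zeta\omega)$, and set
\[
\cM(z,\xi,\eta)=\dot g(i\zeta)(\xi,\eta)+\Re\dot\beta(i\zeta).
\]
Since the equation is cubic, $\zeta=O(|z|)$ and $\cM=\cM_2+O(|z|^3)$. Here $\cM_2$ is a quadratic form in $z$, homogeneous in $\xi$ and in $\eta$. Its coefficients are polynomials in the Taylor coefficients of the cubic part of the equation.

\begin{definition}\label{d:generic}
The equation is \emph{generic} if $\cM_2(z,\xi,\eta)\neq0$ for some $z,\xi,\eta$ with $g_0(\xi,\eta)=0$ and $g_0(\xi,\xi)\neq0$.
\end{definition}

This condition fails on an algebraic set of coefficients. To see that the set is proper, take $\xi=e_1$ and $\eta=e_2$. The equation \eqref{example} gives $\cM_2=2\varepsilon_1|z|^2$. For \eqref{dqnls}, let the only nonzero entries of $g-g_0$ be $h^{11}=2\Re(\bar u\partial_2u)$ and $h^{12}=h^{21}=2\Im(\bar u\partial_2u)$. This gives $\cM_2=4|z|^2$.

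\subsection{Stability of approximate solutions}
For a function $W$, let $\mathbf W=W$ or $(W,\partial W)$ according to the equation, and put
\[
\mathcal E(W)=iW_t+g^{jk}(\mathbf W)\partial_j\partial_kW-N(W,\partial W).
\]

\begin{proposition}\label{p:stab}
For every $M\geq1$ there is $\delta>0$ with the following property. Let $W=W^\hbar$, $0<\hbar\ll1$, be smooth on $[0,\hbar]\times\R^n$ and supported in $|x|\leq3$. Assume that
\begin{equation}\label{W1}
|\mathbf W|\leq\delta,\qquad|\mathbf W|(|\mathbf W|+|\partial\mathbf W|)\leq\delta+M1_{\{|x'|\leq\delta\}},
\end{equation}
and that, with arbitrary constants independent of $\hbar$,
\begin{equation}\label{W2}
|\partial_x^\alpha\mathbf W|\lesssim_\alpha\hbar^{1-|\alpha|}\quad(|\alpha|\geq1),\qquad\|\mathcal E(W)\|_{L^\infty H^{\sigma+1}}\lesssim\hbar^{2\sigma}.
\end{equation}
Then for small $\hbar$ the regular solution with data $W(0)$ exists on $[0,\hbar]$, and
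\[
\|\bfu-\mathbf W\|_{L^\infty H^\sigma}\leq\hbar^\sigma .
\]
\end{proposition}

\begin{proof}
Let $v=\bfu-\mathbf W$. Assume that $\|v\|_{H^\sigma}\leq\hbar^\sigma$ on $[0,T]$, where $T\leq\hbar$. We will show that the metric is nontrapping there and that $\|v\|_{H^\sigma}\lesssim\hbar^{\sigma+1}$. The proposition then follows by continuity and the continuation principle.

\medskip
\emph{Step 1: the equation for the derivatives.} Let $Z=(\hbar^{|\alpha|}\partial^\alpha v)_{|\alpha|\leq\sigma}$ and $g=g(\bfu)$. Subtract the systems for $\bfu$ and $\mathbf W$ and differentiate. Collecting the terms with $\sigma+1$ derivatives on $v$, we get
\begin{equation}\label{Z}
iZ_t+\partial_j(g^{jk}\partial_kZ)=B^j\partial_jZ+\tilde B^j\partial_j\bar Z+F .
\end{equation}
The matrices $B,\tilde B$ are built from $\partial g$ and from the derivatives of the nonlinearity of the system with respect to $\partial\bfu,\partial\bar\bfu$. Hence
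\begin{equation}\label{B}
|\partial g|+|B|+|\tilde B|\leq C|\bfu|(|\bfu|+|\partial\bfu|).
\end{equation}
Apart from the residual, each term of $F$ contains a derivative of $v$ of order at most $\sigma$. Estimate the highest such derivative in $L^2$, and the other factors in $L^\infty$ using \eqref{W2} and Sobolev embedding. This gives
\[
\|F\|_{L^2}\lesssim\hbar^{-1}\|Z\|_{L^2}+\hbar^{2\sigma}.
\]

\medskip
\emph{Step 2: the weights.} The equation gives $\|v_t\|_{H^{n+2}}\lesssim\hbar$. Since $v(0)=0$, Sobolev embedding shows that for each $j$,
\[
\sup_{t\leq T}(|v|^2+|\partial v|^2)\lesssim m_j(x_j):=\int_0^T\!\!\int\la x_j-y_j\ra^{-2}\sum_{|\alpha|\leq n+2}|\partial^\alpha v_t(t,y)|^2\,dy\,dt .
\]
The functions $m_j$ are $O(\hbar)$ in $L^1$ and in every $C^k$. Put
\[
w_1=C\big(M\la x_1\ra^{-2}+m_1\big),\qquad w_j=C\big(\delta\la x_j\ra^{-2}+M\la x_j/\delta\ra^{-2}+m_j\big)\quad(j\geq2).
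\]
By \eqref{W1}, the right side of \eqref{B} is at most $w=\min w_j$ for small $\hbar$. Here $C$ depends only on the equation and on $\sigma$. Also $\int w_1\lesssim M$, and $\int w_j\lesssim M\delta$ for $j\geq2$.

Let $C_0$ be a large constant depending only on $n$ and $\sigma$. If $\delta$ is small in terms of $M$, then Lemma~\ref{l:escape} applies. It shows that $g$ is nontrapping, and it provides a time independent $\Theta$ satisfying \eqref{escape}. We cut $\Theta$ off near $\xi=0$, without changing it for $|\xi|\geq1$.

\medskip
\emph{Step 3: the energy estimate.} Set $x=\hbar y$ and $t=\hbar^2t'$, so that $t'\leq\hbar^{-1}$. We use the $S^m_{1,0}$ calculus in $y$, and continue to compute $H_g\Theta$ in the variable $x$. For $\mathbf Z=(Z,\bar Z)$, the equation \eqref{Z} becomes
\[
\partial_{t'}\mathbf Z=-i\Sigma\mathcal P\mathbf Z+\hbar\Op(\cB)\mathbf Z+\mathrm{err},\qquad\Sigma=\operatorname{diag}(I,-I),\quad\mathcal P=-\partial_{y_j}g^{jk}\partial_{y_k}.
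\]
Here $|\cB|\leq C_0w|\xi|$. The symbol $\mathrm{err}$ denotes any term of size $O(\hbar\|Z\|_{L^2}+\hbar^{2\sigma+2})$, with norms taken in $L^2(dx)$.

By \eqref{W2} and the equation, $\cB$ and $\partial_{t'}\cB$ are bounded in $S^1$. Likewise $\partial_yg$, $\partial_{t'}g$ and $\partial_y\Theta$ are $O(\hbar)$ in $S^0$. Only finitely many seminorms are needed below, their number depending on $n$, and we take $\sigma$ large enough to control them.

To justify the computation, first replace $\mathbf Z$ by $\la\varrho D_y\ra^{-2}\mathbf Z$ and let $\varrho\to0$ at the end. This only adds to $\cB$ a diagonal symbol of size $O(|\partial g||\xi|)$, bounded in $S^1$ uniformly in $\varrho$, which is covered by the choice of $C_0$.

Let $\cB^{o}$ be the off-diagonal blocks of $\cB$. Choose $\chi(\xi)\in S^0$ with values in $[0,1]$, equal to $1$ on $\cC\cap\{|\xi|\geq1\}$, and supported where $|\xi'|\leq|\xi|/2$ and $|\xi|\geq1/2$. On this support $|g(\xi,\xi)|\approx|\xi|^2$. Define
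\[
\mathbf Y=\Op(e^{-\Sigma\Theta})\big(I+\hbar\Op(S)\big)\mathbf Z,\qquad S=\frac{i\chi\Sigma\cB^{o}}{2g(\xi,\xi)}\in S^{-1}.
\]
Both factors are invertible on $L^2$ for small $\hbar$, uniformly, so $\|\mathbf Y\|_{L^2}\approx\|Z\|_{L^2}$.

Since $S$ anticommutes with $\Sigma$, the factor $I+\hbar\Op(S)$ changes $\cB$ into $\cB+2ig(\xi,\xi)\Sigma S=\cB-\chi\cB^{o}$. Commuting $\Op(e^{-\Sigma\Theta})$ with $-i\Sigma\mathcal P$ contributes $-\hbar H_g\Theta$ in both blocks. Every remainder has order zero and carries a factor $\hbar$. Thus
\[
\partial_{t'}\mathbf Y=-i\Sigma\mathcal P\mathbf Y+\hbar\Op(\cB'-H_g\Theta)\mathbf Y+\mathrm{err},\qquad\cB'=e^{-\Sigma\Theta}(\cB-\chi\cB^{o})e^{\Sigma\Theta}.
\]
Let $|\xi|\geq1$. In $\cC$ the matrix $\cB'$ is the block diagonal part of $\cB$. Elsewhere $|\cB'|\leq e^{2\|\Theta\|_\infty}|\cB|$. So \eqref{escape} gives $|\cB'|\leq H_g\Theta$.

The operator $\Sigma\mathcal P$ is symmetric. The sharp G\aa rding inequality for systems \cite{LN} therefore yields
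\[
\|Z(t')\|_{L^2}\lesssim\int_0^{t'}\big(\hbar\|Z\|_{L^2}+\hbar^{2\sigma+2}\big).
\]
Since $t'\leq\hbar^{-1}$, Gronwall's inequality gives $\|Z\|_{L^2}\lesssim\hbar^{2\sigma+1}$. Hence $\|v\|_{H^\sigma}\lesssim\hbar^{\sigma+1}$.
\end{proof}

\subsection{An amplifying background}
Let the equation be generic, with $\cM_2(z_0,\xi_0,\eta)\neq0$. After rescaling $\xi_0$ and making a fixed linear change of coordinates, we may assume that $g_0$ is still diagonal with entries $\pm1$ and that $2g_0\xi_0=e_1$. Then $\eta_1=0$.

For a function $U(x)$ and a covector $\xi$, write
\begin{equation}\label{coeff}
G=g(\mathbf U),\qquad\Xi=2G\xi,\qquad\beta=\xi_l\big(\partial_{p_l}N-\partial_{p_l}g^{jk}\,\partial_j\partial_kU\big),
\end{equation}
where the derivatives of $N$ and $g$ are evaluated at $(U,\partial U)$. Let $\Sigma_0$ be the segment from $0$ to $e_1$.

\begin{lemma}\label{l:back}
For every $\Gamma\geq1$ there is $M$ with the following property. For all $\delta>0$ and $r>1$ there are $U\in C_c^\infty(|x|<3)$, a covector $\xi$ with $|\xi|\approx1$, and $E\neq0$ such that:
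\begin{enumerate}[label=(\roman*)]
\item $\|U\|_{B^{s_0+\iota}_{2,r}}\leq\delta$, and $\mathbf U$ satisfies \eqref{W1};
\item $\Xi=e_1$ on $\Sigma_0$;
\item near $\Sigma_0$ we have $G(\xi,\xi)=E$ and $\operatorname{div}\Xi+2\Re\beta\geq\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be a small nonzero real multiple of $z_0$. Write $g_z$ for $g(z)$ or $g(z,0)$, and set
\[
\xi=\tfrac12g_z^{-1}e_1,\qquad E=g_z(\xi,\xi).
\]
Then $\xi=\xi_0+O(|z|^2)$. So $E\neq0$ and $|\cM(z,\xi,\eta)|\approx|z|^2$; in particular $\zeta\neq0$. Put $\omega=i\zeta\Gamma/\cM$, so that $|z||\omega|\lesssim\Gamma$.

We first find a function $f(y)$ near $y=0$ such that the metric of $f(\eta\cdot x)$ satisfies $g(\xi,\xi)=E$. We seek it in the form
\[
f^{(\iota)}(y)=(1-\iota)z+\omega y+\zeta\varrho,\qquad f(0)=z,\qquad\varrho\in\R .
\]
At the origin, the derivative of the constraint with respect to $\varrho$ is $|\zeta|^2$. The implicit function theorem gives $\varrho=\varrho(y)$ if $\iota=0$. If $\iota=1$ it gives $\varrho=\varrho(y,f)$, and we solve the resulting ODE. Differentiating the constraint at $y=0$ and using $\Re(\bar\zeta\omega)=0$, we find
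\[
f(y)=z+\omega\,\frac{y^{1+\iota}}{(1+\iota)!}+O(y^{2+\iota}).
\]

Choose $\chi_0\in C_c^\infty(|x|<3)$ equal to $1$ for $|x|\leq2$. Choose $\chi\in C_c^\infty(|x'|<1)$ equal to $1$ near $0$. For large $J$ set
\[
U=z\chi_0+\frac1J\sum_{j=J+1}^{2J}U_j,\qquad U_j=\chi_0(x)\chi(2^jx')\big(f(\eta\cdot x)-z\big).
\]
Near $\Sigma_0$ we have $U=f(\eta\cdot x)$. This gives (ii) and the first part of (iii). On $\Sigma_0$, the definitions give $\operatorname{div}\Xi=2\dot g(\omega)(\xi,\eta)$ and $\beta=\dot\beta(\omega)+O(|z|^2)$. Hence
\[
\operatorname{div}\Xi+2\Re\beta=2\Gamma+O(|z|^2)\quad\text{on }\Sigma_0,
\]
which proves the rest of (iii).

For large $J$ we have $|\mathbf U|\lesssim|z|$ and $|\partial\mathbf U|\lesssim|z|+|\omega|1_{\{|x'|\leq2^{-J}\}}$. So \eqref{W1} holds with $M=C\Gamma$, once $z$ is small and $J$ is large.

Finally, $\|U_j\|_{H^k}\lesssim_f2^{j(k-s_0-\iota)}$ for all integers $k\geq0$. Therefore
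\[
\lambda^{s_0+\iota}\|P_\lambda U_j\|_{L^2}\lesssim_f\min(\lambda2^{-j},2^j\lambda^{-1}).
\]
It follows that $\|U\|_{B^{s_0+\iota}_{2,r}}\leq C|z|+C_fJ^{\frac1r-1}$. This is at most $\delta$ if we choose first $z$ small and then $J$ large.
\end{proof}

\subsection{Geometric optics}
Fix $U,\xi,E$ as in Lemma~\ref{l:back}. Let $\alpha\in C_c^\infty$ be supported near $0$. By (ii), if this support is small enough, its image under the flow of $\Xi$ stays in the region where (iii) holds for times $0\leq\tau\leq1$. Let $\mathcal T\subset[0,1]\times\R^n$ be the tube swept out in this way. We seek
\begin{equation}\label{ansatz}
W=U(x)+\hbar b(\tau,x)+\hbar^{1+\iota}V(\tau,x,\theta),\qquad\tau=\frac t\hbar,\quad\theta=\frac{\xi\cdot x-E\tau}\hbar .
\end{equation}
Here $V$ is $2\pi$-periodic in $\theta$, has mean zero, and is supported in $\mathcal T$.

\begin{lemma}\label{l:wkb}
Let $k\geq1$. For $\varsigma\in[0,1]$ and small $\hbar$ there are $b$ and $V=\varsigma(ae^{i\theta}+\hbar\tilde V)$, supported in $|x|\leq3$, with the following properties. The functions $b$, $a=a(\tau,x)$ and $\tilde V$ are bounded in $C^\infty$, uniformly in $\hbar$ and $\varsigma$. Moreover
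\[
\|\mathcal E(W)\|_{L^\infty H^k}\lesssim\hbar^k,\qquad a(0)=\alpha,\qquad\|a(1)\|_{L^2}^2\geq e^\Gamma\|\alpha\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Insert \eqref{ansatz} into the equation and use $G(\xi,\xi)=E$ on $\mathcal T$. We obtain
\begin{align*}
\mathcal E(W)={}&ib_\tau+G^{jk}\partial_j\partial_kU-N(U,\partial U)+O(\hbar)\\
&+\hbar^\iota\Big[\hbar^{-1}E(V_{\theta\theta}-iV_\theta)+iV_\tau+\Xi\cdot\partial_xV_\theta+\phi[b]V_{\theta\theta}\\
&\qquad\qquad-\beta V_\theta-\tilde\beta\bar V_\theta+\mathcal R(V)+O(\hbar)\Big].
\end{align*}
The terms are as follows. The function $\beta$ is given by \eqref{coeff}, and $\tilde\beta(x)$ is smooth. The function $\phi[b]=(Dg(\mathbf U)\mathbf b)(\xi,\xi)$ is real, where $\mathbf b=b$ or $(b,\partial b)$. The term $\mathcal R$ is a quadratic form in $V,V_\theta,V_{\theta\theta}$ and their conjugates. Each $O(\hbar)$ is $\hbar$ times a smooth function of $\hbar$, $x$ and finitely many derivatives of $b$ and $V$. The first line does not involve $V$, and the bracket vanishes when $V=0$.

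The operator $\partial_\theta^2-i\partial_\theta$ multiplies $e^{il\theta}$ by $l-l^2$. It is therefore invertible on the modes $l\neq0,1$. Expand
\[
b=\sum_j\hbar^jb_j,\qquad V=\sum_j\hbar^j(a_je^{i\theta}+V_j'),
\]
where $V_j'$ contains only these modes. At leading order $V_0'=0$. Then $\mathcal R(a_0e^{i\theta})$ has only the modes $0,\pm2$, and the equations for the modes $0$ and $1$ are
\begin{equation}\label{profile}
\begin{aligned}
i\partial_\tau b_0&=N(U,\partial U)-G^{jk}\partial_j\partial_kU+(1-\iota)c_1(x)|a_0|^2,\\
(\partial_\tau+\Xi\cdot\partial_x)a_0&=(\beta-i\phi[b_0])a_0,
\end{aligned}
\end{equation}
with a smooth function $c_1$. We take $b_0(0)=0$ and $a_0(0)=\varsigma\alpha$.

Since $\phi$ is real, $|a_0|^2$ solves a linear transport equation which does not involve $b_0$. So we find in turn $|a_0|^2$, $b_0$ and $a_0$ on $[0,1]$. We also have
\[
\frac d{d\tau}\int|a_0|^2\,dx=\int(\operatorname{div}\Xi+2\Re\beta)|a_0|^2\,dx\geq\Gamma\int|a_0|^2\,dx .
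\]

For $j\geq1$, the term $V_j'$ is determined by the earlier terms, by inverting $\partial_\theta^2-i\partial_\theta$. The pair $(b_j,a_j)$ then solves the linearization of \eqref{profile}, with known sources and zero data. If $\iota=1$ this system is triangular. If $\iota=0$ it consists of two transport equations coupled by terms of order zero. In either case it is solvable on $[0,1]$. Since $\mathcal T$ is invariant under the flow of $\Xi$, the functions $a_j$ and $V_j'$ are supported in $\mathcal T$. The $b_j$ are supported in $|x|\leq3$.

All profiles depend smoothly on $\varsigma$, and $a_j,V_j'$ vanish when $\varsigma=0$. So $V$ has the stated form, with $a=a_0/\varsigma$. Truncate the expansion at $j=2k+2$. The residual is then $O(\hbar^{2k})$ in $C^\infty$ as a function of $(\tau,x,\theta)$, and hence $O(\hbar^k)$ in $L^\infty H^k$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ill}}
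Let $c>0$ be a small constant. Given $\epsilon$, choose $\Gamma$ with $c^2e^{\Gamma/2}\geq\epsilon^{-2}$. Let $M$ be given by Lemma~\ref{l:back}, and then $\delta$ by Proposition~\ref{p:stab}.

Apply Lemma~\ref{l:back} with $\min(\delta/2,c\epsilon)$ in place of $\delta$. If $s<s_0$, use the lemma with $r=2$, together with the embedding $H^{s_0+\iota}\subset B^{s+\iota}_{2,1}$. In either case $\|U\|_{B^{s+\iota}_{2,r}}\lesssim c\epsilon$.

Choose $\alpha$ with $\|\alpha\|_{L^2}=c\epsilon$, and apply Lemma~\ref{l:wkb} with $k=2\sigma$ and $\varsigma=\hbar^{s-1}$. Since $s>1$, we have $\mathbf W\to\mathbf U$ in $L^\infty_tC^1_x$ as $\hbar\to0$. Thus \eqref{W1} and \eqref{W2} hold for small $\hbar$. By Proposition~\ref{p:stab}, the regular solution with data $W(0)\in C_c^\infty$ exists up to time $T=\hbar$.

A function $F(x,\theta)$ which is bounded in $C^\infty$ and has fixed compact support in $x$ gives rise to a function of $x$ of size $O(\hbar^{-j})$ in each $H^j$, $j\geq0$. By interpolation its size in $B^{s+\iota}_{2,1}$ is $O(\hbar^{-s-\iota})$. Applying this to $\tilde V$, we obtain
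\[
u(t)=U+\hbar^{s+\iota}a(\tau)e^{i\theta}+O(\hbar)\qquad\text{in }B^{s+\iota}_{2,1}.
\]
The middle term is concentrated at frequency $\xi/\hbar$. Its norm in any $B^{s+\iota}_{2,r}$ is comparable to $\|a(\tau)\|_{L^2}$, up to an error $o(1)$, with constants depending only on $s$ and $n$. Therefore
\[
\|u(0)\|_{B^{s+\iota}_{2,r}}\leq Cc\epsilon+o(1),\qquad\|u(\hbar)\|_{B^{s+\iota}_{2,\infty}}\geq C^{-1}c\epsilon\,e^{\Gamma/2}-Cc\epsilon-o(1).
\]
We may assume that $\epsilon\leq1$. If $c$ is small in terms of $C$, and then $\hbar$ is small, the first norm is below $\epsilon$ and the second exceeds $\epsilon^{-1}$. \qed

\begin{thebibliography}{99}

\bibitem{BGT} N.~Burq, P.~G\'erard, and N.~Tzvetkov. Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds. \emph{Amer. J. Math.}, 126:569--605, 2004.

\bibitem{Chi} H.~Chihara. Local existence for semilinear Schr\"odinger equations. \emph{Math. Japon.}, 42:35--51, 1995.

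\bibitem{Doi} S.~Doi. On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions. \emph{J. Math. Kyoto Univ.}, 34:319--328, 1994.

\bibitem{Glimm} J.~Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. \emph{Comm. Pure Appl. Math.}, 18:697--715, 1965.

\bibitem{IPT} M.~Ifrim, B.~Pineau, and D.~Tataru. Global solutions for cubic quasilinear ultrahyperbolic Schr\"odinger flows. arXiv:2504.06230.

\bibitem{IPT2} M.~Ifrim, B.~Pineau, and D.~Tataru. Rough global solutions for 3D gravity waves with nonlocalized data. arXiv:2611.36584.

\bibitem{IT1} M.~Ifrim and D.~Tataru. Global solutions for 1D cubic dispersive equations, part III: the quasilinear Schr\"odinger flow. \emph{Invent. Math.}, 2025. arXiv:2306.00570.

\bibitem{IT} M.~Ifrim and D.~Tataru. Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions. arXiv:2404.09970.

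\bibitem{JO} I.-J.~Jeong and S.-J.~Oh. Illposedness for dispersive equations: degenerate dispersion and Takeuchi--Mizohata condition. arXiv:2308.15408.

\bibitem{KT} M.~Keel and T.~Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.}, 120:955--980, 1998.

\bibitem{KPRV} C.~E.~Kenig, G.~Ponce, C.~Rolvung, and L.~Vega. The general quasilinear ultrahyperbolic Schr\"odinger equation. \emph{Adv. Math.}, 206:402--433, 2006.

\bibitem{KPV} C.~E.~Kenig, G.~Ponce, and L.~Vega. The Cauchy problem for quasi-linear Schr\"odinger equations. \emph{Invent. Math.}, 158:343--388, 2004.

\bibitem{LN} P.~D.~Lax and L.~Nirenberg. On stability for difference schemes; a sharp form of G\aa rding's inequality. \emph{Comm. Pure Appl. Math.}, 19:473--492, 1966.

\bibitem{MMT2} J.~L.~Marzuola, J.~Metcalfe, and D.~Tataru. Quasilinear Schr\"odinger equations, II: Small data and cubic nonlinearities. \emph{Kyoto J. Math.}, 54:529--546, 2014.

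\bibitem{MMT3} J.~L.~Marzuola, J.~Metcalfe, and D.~Tataru. Quasilinear Schr\"odinger equations III: Large data and short time. \emph{Arch. Ration. Mech. Anal.}, 242:1119--1175, 2021.

\bibitem{Miz} S.~Mizohata. \emph{On the Cauchy problem}. Academic Press, 1985.

\bibitem{PT} B.~Pineau and M.~A.~Taylor. Low regularity solutions for the general quasilinear ultrahyperbolic Schr\"odinger equation. \emph{Arch. Ration. Mech. Anal.}, 248, 2024. arXiv:2310.19221.

\bibitem{PV} F.~Planchon and L.~Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 42:261--290, 2009.

\bibitem{Rauch} J.~Rauch. \emph{Hyperbolic partial differential equations and geometric optics}. American Mathematical Society, 2012.

\bibitem{SZ} J.~Shao and Y.~Zhou. Local well-posedness for the quasilinear Schr\"odinger equations via the generalized energy method. arXiv:2311.02556.

\bibitem{Tao} T.~Tao. Global regularity of wave maps. II. Small energy in two dimensions. \emph{Comm. Math. Phys.}, 224:443--544, 2001.

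\end{thebibliography}

\end{document}
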